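\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,amsthm}
\usepackage{hyperref}

\newcounter{n}
\numberwithin{n}{section}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[n]{Lemma}
\newtheorem{theorem}[n]{Theorem}
\newtheorem{corollary}[n]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[n]{Definition}

\renewcommand\phi\varphi
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\W{\mathcal W}
\newcommand\Var{\operatorname{Var}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\title[Emergent rotational symmetry]{Emergent rotational symmetry in the solid-on-solid model and the three-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

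\begin{abstract}
The three-dimensional Ising model and its solid-on-solid approximation are predicted to forget the directions of the lattice near the roughening point and near the critical point.
Symmetry restoration of this kind has been derived from integrability in two dimensions and from expansions in high dimensions.
Our first main result concerns interfaces.
In both models, the Wulff shape of the step free energy, which describes the facet of the crystal, is a disc up to a relative error $O(m^2\log(1/m))$, where $m$ is its radius.
The same holds for the Wulff shape of the Ising interface in a slab.
Our second main result concerns the bulk.
In every dimension, and in particular on $\Z^3$, the Fourier transform of the Ising two-point function is rotationally invariant up to a relative error $O(|p|^2)$, uniformly in the temperature.
Every scaling limit of the critical magnetisation field therefore has a rotationally invariant covariance.
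Both results follow from reflection positivity and a classical theorem on separately holomorphic functions, and the constants do not depend on the model.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background on interfaces and lattice effects}

At low temperature, the interface between the two phases of the Ising model on $\Z^3$ is governed by the lattice.
A horizontal interface is localised, and the equilibrium crystal is close to a cube.
The expected effect of heating the system is as follows.
\begin{itemize}
\item A unit step in a horizontal interface costs a free energy per unit length which depends on its direction. The Wulff shape of this \emph{step free energy} is identified with the facet of the crystal~\cite{MS}. At the roughening point the facet should shrink to a point, and it should become a disc while doing so.
\item Between the roughening point and the critical point the interface should be delocalised. As the critical point is approached, the whole crystal should become round.
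\item At and near the critical point, bulk correlations should be rotationally invariant at large distances.
\end{itemize}
The first prediction also applies to the solid-on-solid model, in which the interface is replaced by the graph of a height function.

Delocalisation has seen much progress.
For the solid-on-solid model it was proved at high temperature in~\cite{FS}.
Lammers and Ott~\cite{LO} gave another proof, valid at every slope, and established the FKG lattice condition for the absolute height.
Lammers~\cite{Lam} then proved that the transition is sharp and continuous.
For the Ising model, tilted interfaces are now understood at low temperature~\cite{LL}, and there is no roughening transition in dimension four and higher~\cite{JL}.
Rotational symmetry is a separate matter, and it is the subject of this article.

\subsection{Earlier results on rotational symmetry}

Let us list the results that are closest to ours.
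\begin{enumerate}
\item For the planar Ising model, the critical correlations are conformally covariant~\cite{CHI}, and the Wulff crystal becomes round at the critical point~\cite{CM}. These results use integrability.
\item The critical planar random-cluster model with $1\leq q\leq 4$ is asymptotically rotationally invariant~\cite{DKKMO}, and the Wulff shape of the self-dual model becomes round as $q\downarrow4$~\cite{MM}. The mechanism is the star-triangle transformation. Rotational invariance is in turn an input to the convergence of the six-vertex model to the Gaussian free field~\cite{DKLM}.
\item For the discrete Gaussian model, isotropic Gaussian limits have been obtained throughout the rough phase~\cite{OAI}. There is no facet in that phase.
\item In high dimensions, isotropy follows from the lace expansion; see~\cite{Sak} for the Ising model and~\cite{LS} for Wulff shapes in related models.
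\end{enumerate}
None of these methods covers the Ising model on $\Z^3$ or the facet of the solid-on-solid model.
There, the inequalities of Messager and Miracle-Sol\'e~\cite{MMS} compare different directions up to a constant factor in the distance, and we know of no result in which this factor tends to one.

\subsection{An informal description of the main results}

We prove that small facets are round (Theorem~\ref{thm:facet}).
We prove the same for the Wulff shape of the near-critical Ising interface in a slab whose thickness is small compared with the inverse surface tension (Theorem~\ref{thm:slab}).
Finally, we prove that the two-point function of the Ising model is asymptotically isotropic in every dimension, including at the critical point of $\Z^3$ (Theorem~\ref{thm:bulk}).

The mechanism is the same in each case.
Reflection positivity along the axes makes the Fourier transform holomorphic in each momentum separately.
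Separately holomorphic functions extend automatically to a larger set, and in the present case the real points of that set are bounded by a curve which is almost a circle.
This shows that the Fourier transform decreases as one moves along that curve from an axis towards a diagonal.
Reflection positivity along the diagonals gives the opposite monotonicity, along a slightly different curve.
The Fourier transform is thus almost constant on circles.

The spectral representation that we use is classical; see~\cite{ADC}, and~\cite{DKLM} for height functions.
The idea of combining it with separate holomorphy goes back to Osterwalder and Schrader~\cite{OS}, who assume Euclidean invariance.
Here the invariance is the conclusion.

Let us also say what is not proved.
We do not show that the Ising interface on $\Z^3$ delocalises near the critical point.
We treat that interface in slabs, with bounds that are uniform in the thickness, and we do not identify the limit of infinite thickness.
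In particular, the roundness of the full three-dimensional crystal remains open.
Our bulk result concerns two-point functions only.

\subsection{Organisation of the article}
Section~\ref{sec:main} gives the definitions and the statements.
Section~\ref{sec:background} collects the two classical tools.
Sections~\ref{sec:real} and~\ref{sec:wulff} prove two model-independent theorems, about real and imaginary momenta respectively.
Section~\ref{sec:steps} applies them to interfaces, and Section~\ref{sec:bulk} to the bulk.

\section{Main results}
\label{sec:main}

\subsection{Correlation functions and interface models}

\begin{definition}[mirrors, admissible functions]
A \emph{mirror} of $\Z^d$ is a hyperplane $\{x_i=k/2\}$ or $\{x_i\pm x_j=k\}$, where $i\neq j$ and $k\in\Z$.
Let $\theta$ denote the associated reflection.
A function $G:\Z^d\to\R$ is \emph{reflection positive} for this mirror if
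\[
\sum\nolimits_{a,b}c_a\overline{c_b}\,G(a-\theta b)\geq0
\]
for every finitely supported $c:\Z^d\to\C$ whose support lies in a closed half-space bounded by the mirror.
It is \emph{admissible} if it is reflection positive for every mirror, and invariant under permutations and sign changes of the coordinates.
If $G$ is summable, write $\hat G(p):=\sum_xG(x)e^{ip\cdot x}$.
\end{definition}

\begin{definition}[Wulff shape, mass]
For $G:\Z^2\to(0,\infty)$, the \emph{Wulff shape} $\W(G)$ is the closure of the convex set
\[
\Big\{\lambda\in\R^2:\sum\nolimits_xG(x)e^{\lambda\cdot x}<\infty\Big\}.
\]
The \emph{mass} is $m(G):=\sup\{t\geq0:(t,0)\in\W(G)\}$, with $\sup\emptyset:=0$.
Write $B(r)$ for the closed Euclidean disc of radius $r$ around the origin.
\end{definition}

If $-\log G(x)=\|x\|+o(|x|)$ for some norm $\|\cdot\|$, then $\W(G)$ is the set of $\lambda$ with $\lambda\cdot x\leq\|x\|$ for all $x$.
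This is the usual Wulff construction, and $m(G)=\|e_1\|$.

\begin{definition}[the three models]
\label{def:models}
Each model has a countable spin space $\Sigma$, a site weight $\rho$, a symmetric edge weight $w$, a boundary spin $\eta$, and a bijection $U$ of $\Sigma$ which preserves $\rho$ and $w$.
For finite $\Lambda\subset\Z^2$, the measure $\mu_\Lambda$ gives to a configuration $\phi\in\Sigma^{\Z^2}$, equal to $\eta$ off $\Lambda$, a probability proportional to $\prod_{x\in\Lambda}\rho(\phi_x)\prod_{xy}w(\phi_x,\phi_y)$.
The second product is over the edges meeting $\Lambda$.
Fix $\beta>0$ and $n\geq2$.
\begin{enumerate}
\item \emph{The solid-on-solid model.} Here $\Sigma=\Z$, $\rho=1$, $w(k,l)=e^{-\beta|k-l|}$, $\eta=0$ and $Uk=k+1$. We suppose that $\beta$ is in the localised phase, meaning that a shift-invariant Gibbs measure exists.
\item \emph{The horizontal Ising interface.} A spin is a column $\sigma\in\{\pm1\}^{\{-n,\dots,n-1\}}$, extended by $\sigma_n:=-\sigma_{-n}$. Set $\rho(\sigma)=\exp(\beta\sum_{z=-n}^{n-1}\sigma_z\sigma_{z+1})$, $w(\sigma,\sigma')=e^{\beta\sigma\cdot\sigma'}$ and $(U\sigma)_z=\sigma_{z+1}$. The column $\eta$ is $+$ for $z\geq0$ and $-$ for $z<0$. This is the antiperiodic slab of~\cite{JL} with Dobrushin boundary conditions, and $U$ moves the interface by one unit.
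\item \emph{The Ising slab.} A spin is a column $\sigma\in\{\pm1\}^n$. Set $\rho(\sigma)=\exp(\beta\sum_{z=1}^{n-1}\sigma_z\sigma_{z+1})$, $w(\sigma,\sigma')=e^{\beta\sigma\cdot\sigma'}$, $U\sigma=-\sigma$ and $\eta\equiv+$.
\end{enumerate}
In each case $\mu_\Lambda$ converges as $\Lambda\uparrow\Z^2$ (Lemma~\ref{lem:limit}), and we call the limit $\mu$.
\end{definition}

\begin{definition}[step function]
\label{def:step}
Let $\gamma$ be a path in the dual lattice from $a$ to $b$.
For a directed edge $xy$ of $\Z^2$, let $\alpha_\gamma(xy)$ be the signed number of times that $\gamma$ crosses it.
Define
\[
f_\gamma(\phi):=\prod_{xy}\frac{w(\phi_x,U^{\alpha_\gamma(xy)}\phi_y)}{w(\phi_x,\phi_y)},
\qquad
G(b-a):=\mu(f_\gamma),
\]
where each edge appears once in the product.
Lemma~\ref{lem:step} shows that $G$ is well defined.
\end{definition}

Thus $G(x)$ is the ratio of the partition functions with and without a defect joining two points that differ by $x$.
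In the first two models the defect is a unit step.
The decay rate of $G$ is then the step free energy, and we call $\W(G)$ the \emph{facet}.
See~\cite{MS,DL} for the relation between step free energies and the cusp of the surface tension, which we do not use.
In the third model the defect is an interface running across the slab, and $\W(G)$ is the Wulff crystal of the slab.

\subsection{Statement of the main results}

We begin with interfaces.

\begin{theorem}[small facets and crystals are round]
\label{thm:facet}
There is a universal constant $C$ with the following property.
Consider any of the three models, with any $\beta$ and $n$, and suppose that the mass $m$ of its step function $G$ lies in $(0,1/2]$.
Then
\begin{equation}
\label{eq:round}
B\big((1-Cm^2)\,m\big)\subset\W(G)\subset B\big((1+Cm^2\log(1/m))\,m\big).
\end{equation}
\end{theorem}

A facet which shrinks continuously to a point, as predicted at the roughening transition, therefore converges to a disc after rescaling.
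For the next theorem, let $\beta_c$ be the critical point of the Ising model on $\Z^3$, and let $\tau(\beta)$ be its surface tension in a coordinate direction.

\begin{theorem}[the near-critical interface]
\label{thm:slab}
The mass of the Ising slab satisfies $m\leq n\tau(\beta)$, and $\tau(\beta)\to0$ as $\beta\downarrow\beta_c$.
Consequently, if $\beta\downarrow\beta_c$ and $n=n(\beta)$ is such that $n\tau(\beta)\to0$ and $m>0$, then $\W(G)/m$ converges to the unit disc.
\end{theorem}

Scaling theory predicts that $1/\tau$ is of the order of the squared correlation length, so that these slabs may be much thicker than the correlation length.
Their tension should then be asymptotic to $n$ times that of $\Z^3$ in each direction.
This would make the coordinate sections of the three-dimensional crystal round, but we have not proved it.

We now turn to the bulk.
Let $G_\beta(x):=\langle\sigma_0\sigma_x\rangle^+_\beta-(\langle\sigma_0\rangle^+_\beta)^2$ be the truncated two-point function of the nearest-neighbour Ising model on $\Z^d$.
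For a function $f$ on $\R^d$, write $\Phi_L(f):=\sum_xf(x/L)\sigma_x$.

\begin{theorem}[isotropy of the Ising two-point function]
\label{thm:bulk}
Let $d\geq2$.
\begin{enumerate}
\item There is a constant $C_d$ such that, for every $\beta\neq\beta_c(d)$,
\[
\hat G_\beta(p)\leq(1+C_d|p|^2)\,\hat G_\beta(q)\qquad\text{whenever }|p|=|q|\leq1.
\]
\item For each nonzero $f\in C_c^\infty(\R^d)$ there are constants $C_f$ and $L_f$ such that
\[
\left|\frac{\Var_\beta\Phi_L(f\circ R)}{\Var_\beta\Phi_L(f)}-1\right|\leq\frac{C_f}{L^2}
\]
for every $R\in O(d)$, every $L\geq L_f$ and every $\beta\leq\beta_c(d)$, including $\beta=\beta_c(d)$.
\end{enumerate}
\end{theorem}

Thus, whichever normalisation and subsequence are chosen, a limit of the covariance of the critical or near-critical magnetisation field is rotationally invariant.
On $\Z^3$ the true exponent of the error is estimated numerically to be about $2.02$~\cite{CPRV}, against the exponent $2$ proved here.

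All of the above follows from two statements which do not refer to a model.

\begin{theorem}[real momenta]
\label{thm:real}
If $G:\Z^d\to\R$ is admissible and summable, then $\hat G(p)\leq(1+C_d|p|^2)\hat G(q)$ whenever $|p|=|q|\leq1$.
The constant depends only on $d$.
\end{theorem}

\begin{theorem}[imaginary momenta]
\label{thm:imag}
Let $G:\Z^2\to(0,\infty)$ be admissible, and suppose that $G(x)/G(y)$ is bounded over pairs of neighbours $x,y$.
If $m=m(G)\in(0,1/2]$, then~\eqref{eq:round} holds with a universal constant $C$.
\end{theorem}

The exponent $2$ is optimal in both theorems, as the Green function of the killed simple random walk shows.

\section{Background on reflection positivity and separate holomorphy}
\label{sec:background}

Throughout Sections~\ref{sec:background}--\ref{sec:wulff}, the letters $c$ and $C$ and the symbol $O(\cdot)$ refer to universal constants.

\subsection{The spectral representation}

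Call $g:\Z^2\to\R$ \emph{axial} if it is summable, invariant under the symmetries of the square, and reflection positive for the mirrors $\{x_1=0\}$ and $\{x_1=1/2\}$.
For such a function, define $F:[0,1]^2\to\R$ by
\[
F(s,t):=\hat g(p_1,p_2),\qquad s=\sin^2(p_1/2),\quad t=\sin^2(p_2/2).
\]
This function is continuous and symmetric.

\begin{lemma}
\label{lem:spectral}
Let $g$ be axial.
For each $t=\sin^2(p_2/2)\in[0,1]$ there is a finite positive measure $\nu_t$ on $[0,1)$ such that
\begin{equation}
\label{eq:spectral}
\sum_yg(k,y)e^{ip_2y}=\int u^{|k|}\,d\nu_t(u),
\qquad
F(s,t)=\int\frac{1-u^2}{(1-u)^2+4us}\,d\nu_t(u).
\end{equation}
In particular:
\begin{enumerate}
\item $F(\cdot,t)$ extends holomorphically to $\C\smallsetminus(-\infty,0]$, and the extension is either constant or non-real at every non-real point,
\item On $[0,\infty)$, the function $F(\cdot,t)$ is nonnegative and non-increasing, while $s\mapsto sF(s,t)$ is non-decreasing.
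\end{enumerate}
\end{lemma}

\begin{proof}
Write $h(k)$ for the first sum in~\eqref{eq:spectral}.
Apply reflection positivity with coefficients of the form $c(a_1)e^{ip_2a_2}1_{\{|a_2|\leq N\}}$, divide by $2N$, and let $N\to\infty$.
The two mirrors show that the matrices $(h(k+l))_{k,l\geq0}$ and $(h(k+l+1))_{k,l\geq0}$ are positive semidefinite.
By the solution of the Stieltjes moment problem, $h$ is the moment sequence of a measure on $[0,\infty)$.
This measure lives on $[0,1)$ because $h(k)\to0$.
Summing against $e^{ip_1k}$ gives the second formula, and both properties can be read off from its integrand.
\end{proof}

The diagonal mirrors enter only through the following observation.
Put $g^\diamond(j,k):=g(j+k,j-k)$.
In these coordinates on the even sublattice, the mirrors $\{x_1+x_2=0\}$ and $\{x_1+x_2=1\}$ become $\{j=0\}$ and $\{j=1/2\}$.
Hence, \emph{if $g$ is admissible and summable, then both $g$ and $g^\diamond$ are axial}.
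Their Fourier transforms are related by
\begin{equation}
\label{eq:diamond}
2\,\widehat{g^\diamond}(p_1+p_2,p_1-p_2)=\hat g(p_1,p_2)+\hat g(p_1+\pi,p_2+\pi).
\end{equation}

\subsection{The cross theorem}
\label{subsec:cross}

Fix real numbers $a<b<1$, and put $D:=\C\smallsetminus(-\infty,a]$ and $I:=[b,1]$.
Let $\omega:D\to[0,1)$ be the continuous function which vanishes on $I$, is harmonic on $D\smallsetminus I$, and has boundary value $1$ on $(-\infty,a]$.
We use the following case of the cross theorem of Bernstein and Siciak; see~\cite{Sic} and~\cite[Chapter~5]{JP}.

\begin{theorem*}
Suppose that a function on $(D\times I)\cup(I\times D)$ is holomorphic on $D$ in each variable whenever the other variable is fixed in $I$.
Then it extends to a holomorphic function on $\Omega:=\{(s,t)\in D^2:\omega(s)+\omega(t)<1\}$.
\end{theorem*}

The function $\omega$ is explicit.
Define
\begin{equation}
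\label{eq:SC}
\zeta(s):=\kappa\int_s^b\frac{dy}{\sqrt{(y-a)(b-y)(1-y)}},
\end{equation}
with $\kappa>0$ chosen such that $\zeta(a)=1$.
By the Schwarz--Christoffel formula, $\zeta$ maps $\C\smallsetminus((-\infty,a]\cup[b,\infty))$ conformally onto a rectangle $\{0<\Re z<1,\ |\Im z|<K\}$, and $\omega=\Re\zeta$.
In particular, $\omega$ decreases strictly from $1$ to $0$ on $[a,b]$.
The M\"obius involution $\iota$ given by
\[
(1-s)(1-\iota(s))=(1-a)(1-b)
\]
exchanges $[b,1]$ with $[-\infty,a]$, so that $\omega\circ\iota=1-\omega$.
Therefore, for real $s,t\in(a,b]$,
\begin{equation}
\label{eq:realpoints}
(s,t)\in\Omega\quad\Longleftrightarrow\quad(1-s)(1-t)<(1-a)(1-b).
\end{equation}
This equivalence is where circles come from: for small momenta, $(1-s)(1-t)$ is $1-|p|^2/4$ to leading order.

\section{Isotropy at real momenta}
\label{sec:real}

This section proves Theorem~\ref{thm:real}.
The main step is the following exact monotonicity.

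\begin{lemma}
\label{lem:monotone}
Let $g$ be axial, and let $0\leq a<b<1$.
If $s,t\in[a,b]$ satisfy $(1-s)(1-t)=(1-a)(1-b)$, then $F(s,t)\leq F(a,b)$.
\end{lemma}

\begin{proof}
Fix a real number $M>F(a,b)$, and use the notation of Subsection~\ref{subsec:cross}.
We claim that $F(s,t)\neq M$ for all $s\in D$ and $t\in I$.
For real $s>a$ we have $F(s,t)\leq F(a,t)\leq F(a,b)<M$.
For non-real $s$, Lemma~\ref{lem:spectral} says that either $F(s,t)$ is not real, or $F(\cdot,t)$ is constant and thus smaller than $M$.
The claim follows, and by symmetry it also holds with the variables exchanged.
The function $1/(M-F)$ therefore satisfies the hypothesis of the cross theorem.
Let $E$ denote its extension to $\Omega$.

Now fix $t\in(a,b]$.
The open set $\{s\in D:(s,t)\in\Omega\}$ contains the real segment $(\iota(t),1]$, by~\eqref{eq:realpoints} and because $\omega$ vanishes on $I$.
Both $E(\cdot,t)$ and $F(\cdot,t)$ are holomorphic on this open set, and
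\[
E(s,t)\,(M-F(s,t))=1
\]
for $s\in I$.
By the identity theorem, this equation holds on the whole segment.
Thus $F(\cdot,t)$ avoids the value $M$ there.
Since $F(1,t)\leq F(b,a)<M$, continuity gives $F(\iota(t),t)\leq M$.
Let $M$ decrease to $F(a,b)$.
The remaining case $t=a$ is trivial.
\end{proof}

In the rest of this section, $X\preceq Y$ means that $X\leq(1+Cr^2)Y$, where $r$ is the length of the momentum under consideration.

\begin{lemma}
\label{lem:sandwich}
If $g$ is axial and $r=|p|\leq\sqrt2$, then
\[
\hat g(r/\sqrt2,r/\sqrt2)\preceq\hat g(p)\preceq\hat g(r,0).
\]
\end{lemma}

\begin{proof}
We may suppose that $0\leq p_2\leq p_1$.
Consider the level curve of the function $q\mapsto\cos(q_1/2)\cos(q_2/2)$ through $p$.
It meets the axis at a point $(r',0)$ and the diagonal at a point $(r'',r'')/\sqrt2$.
Expanding $\log\cos$ shows that the logarithms of $r'/r$ and $r''/r$ are $O(r^2)$.
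Apply Lemma~\ref{lem:monotone} once with $(a,b)=(0,\sin^2(r'/2))$, and once with $(a,b)=(\sin^2(p_2/2),\sin^2(p_1/2))$; there is nothing to prove when $a=b$.
This gives
\[
\hat g(r''/\sqrt2,r''/\sqrt2)\leq\hat g(p)\leq\hat g(r',0).
\]
Finally, if $k\geq1$ and $kq\in[0,\pi]^2$, then $\sin^2(kq_i/2)\leq k^2\sin^2(q_i/2)$.
Lemma~\ref{lem:spectral} therefore yields $\hat g(kq)\leq\hat g(q)\leq k^4\hat g(kq)$.
This allows us to replace $r'$ and $r''$ by $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Suppose first that $d=2$, and write $g=G$.
Fix $r\leq1$, and put $X:=\hat g(r,0)$ and $Y:=\hat g(r/\sqrt2,r/\sqrt2)$.
By Lemma~\ref{lem:sandwich} it suffices to show that $X\preceq Y$.
That same lemma, applied to $g^\diamond$, gives $\widehat{g^\diamond}(r,r)\preceq\widehat{g^\diamond}(\sqrt2r,0)$.
By~\eqref{eq:diamond}, this reads
\[
X+\hat g(\pi+r,\pi)\preceq Y+\hat g(\pi+r/\sqrt2,\pi+r/\sqrt2).
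\]
Let $N:=F(1,1)$.
Lemma~\ref{lem:spectral} shows that $N\leq F(s,t)\leq N/st$ on $(0,1]^2$.
Hence the second term on the left is at least $N$, the second term on the right is at most $(1+Cr^2)N$, and $N\leq Y$.
Subtracting $N$ from both sides gives $X\preceq Y$.

Now let $d\geq3$.
For fixed $p_3,\dots,p_d$, the function
\begin{equation}
\label{eq:reduce}
g(x_1,x_2):=\sum\nolimits_{x_3,\dots,x_d}G(x)e^{i(p_3x_3+\dots+p_dx_d)}
\end{equation}
is real, summable and admissible.
Reflection positivity is inherited through the averaging used in Lemma~\ref{lem:spectral}.
The planar case shows that $\hat G(p)$ changes by a factor of at most $1+C|p|^2$, in either direction, when $(p_1,p_2)$ is replaced by $((p_1^2+p_2^2)^{1/2},0)$.
Repeating this for the pairs of coordinates $(1,3),\dots,(1,d)$ compares $\hat G(p)$ with $\hat G(|p|,0,\dots,0)$, which proves the theorem.
\end{proof}

\section{Isotropy of Wulff shapes}
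\label{sec:wulff}

This section proves Theorem~\ref{thm:imag}.
The Wulff shape is determined by singularities of $\hat G$, and these may carry too little weight to be seen by Theorem~\ref{thm:real}.
We therefore apply the cross theorem to $\hat G$ itself.
The first subsection places an almost round set inside the Wulff shape.
The second shows that the Wulff shape cannot stick out of this set without doing so on the diagonal.

In both subsections, $g$ is a positive axial function with mass $m\in(0,1]$.
Write $\varrho(\vartheta)$ for the distance from the origin to the boundary of $\W(g)$ in the direction with angle $\vartheta$.
Convexity and symmetry imply that
\begin{equation}
\label{eq:trivial}
m/\sqrt2\leq\varrho(\vartheta)\leq\sqrt2\,m.
\end{equation}
Put $M:=\sinh^2(m/2)<1$.
Since $\cosh k\lambda$ is a polynomial in $\sinh^2(\lambda/2)$ with nonnegative coefficients, we have
\[
\sum\nolimits_xg(x)e^{\lambda\cdot x}=P(S_1,S_2),\qquad S_i:=\sinh^2(\lambda_i/2),
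\]
where $P$ is a power series with nonnegative coefficients.
It converges near the origin, and $P(-s,-t)=F(s,t)$ for small $s,t\geq0$.
We shall use Pringsheim's theorem: a power series in one variable with nonnegative coefficients converges on every interval $[0,r)$ along which its sum can be continued analytically.

\subsection{The inner bound}

Define
\[
\mathcal E:=\{\lambda\in\R^2:\cosh(\lambda_1/2)\cosh(\lambda_2/2)\leq\cosh(m/2)\}.
\]
The product formula for $\cosh$ and a Taylor expansion show that
\begin{equation}
\label{eq:E}
B((1-Cm^2)m)\subset\mathcal E\subset B(m).
\end{equation}
Let $\Omega$ be the set of Subsection~\ref{subsec:cross} for $a=-M$ and $b=0$.

\begin{lemma}
\label{lem:inner}
The function $P$ extends from a neighbourhood of the origin to a holomorphic function on $-\Omega$.
Moreover, $\mathcal E\subset\W(g)$.
\end{lemma}

\begin{proof}
The first sum in~\eqref{eq:spectral} is bounded by $\sum_yg(k,y)$, which decays faster than $e^{-m'|k|}$ for each $m'<m$.
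Thus $\nu_t$ is supported in $[0,e^{-m}]$, and $F(\cdot,t)$ is holomorphic on $\C\smallsetminus(-\infty,-M]$ for every $t\in[0,1]$.
The cross theorem extends $F$ to $\Omega$, which proves the first statement.

Suppose that $S_1,S_2\geq0$ and $(1+S_1)(1+S_2)<1+M$.
By~\eqref{eq:realpoints}, the segment from the origin to $(S_1,S_2)$ lies in $-\Omega$.
Pringsheim's theorem, applied along this segment, shows that $P(S_1,S_2)$ converges.
Since $1+S_i=\cosh^2(\lambda_i/2)$, this is the second statement.
\end{proof}

\subsection{The outer bound}

\begin{lemma}
\label{lem:harnack}
There is a universal constant $\delta_0\in(0,1/2)$ with the following property.
If $\vartheta\in[\pi/8,3\pi/8]$, $\delta\in(0,\delta_0]$ and $\varrho(\vartheta)>(1+\delta)m$, then
\[
\varrho(\pi/4)\geq\Big(1+\frac{c\,\delta}{\log(1/\delta)}-Cm^2\Big)m.
\]
\end{lemma}

\begin{proof}
We first change coordinates so that the boundary of $\Omega$ becomes flat.
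For the present values of $a$ and $b$, the map~\eqref{eq:SC} takes the form
\[
\zeta(-MA)=\kappa'\int_0^A\frac{dy}{\sqrt{y(1-y)(1+My)}}.
\]
Write $A=\psi(z)$ for its inverse, defined on the rectangle $Q=\{0<\Re z<1,\ |\Im z|<K\}$.
The formula shows the following, uniformly in $M\leq1$.
The height $K$ is bounded below by some $K_0\in(0,1)$.
On each compact subinterval of $(0,1)$, the function $\psi$ stays away from $0$ and $1$ and its derivative is bounded below.
On a fixed complex neighbourhood of that subinterval, $\psi'$ is bounded above.
By Lemma~\ref{lem:inner}, the function
\[
\Psi(z_1,z_2):=P(M\psi(z_1),M\psi(z_2))
\]
is holomorphic on $\{z\in Q^2:\Re(z_1+z_2)<1\}$.
Real points $z$ correspond to vectors $\lambda\in(0,m)^2$ through $\sinh^2(\lambda_i/2)=M\psi(z_i)$.
The line $z_1+z_2=1$ corresponds to the boundary of $\mathcal E$.

Let $\lambda^0$ be the boundary point of $\mathcal E$ in direction $\vartheta$, and let $z^0$ be the corresponding point.
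The restriction on $\vartheta$ ensures that $z^0\in[c_0,1-c_0]^2$ for a universal $c_0>0$.
Since $|\lambda^0|\leq m$, the series $P$ converges at the point corresponding to $(1+\delta)\lambda^0$.
It therefore converges on the polydisc $\{|S_i|<(1+\delta)^2M\psi(z_i^0)\}$.
It follows that $\Psi$ extends holomorphically to the ball of radius $c_1\delta$ around $z^0$, for a universal $c_1>0$.
The two definitions agree on the overlap, because it is convex and they agree near the real segment leading to $z^0$.

Now use the variables $v:=z_1+z_2$ and $w:=z_1-z_2$, and write $w^0:=z_1^0-z_2^0$.
Put $\varepsilon:=c_1\delta/10$, and choose $\delta_0$ so small that $\varepsilon<\min(c_0,K_0)/10$.
Let $\Delta$ be the rectangle $\{|\Re w|\leq1-c_0,\ |\Im w|\leq K_0/2\}$.
Then $\Psi$ is holomorphic near each of the two sets
\[
\{|v-1+\varepsilon|<\varepsilon\}\times\Delta
\qquad\text{and}\qquad
\{|v-1+\varepsilon|<2\varepsilon\}\times\{|w-w^0|\leq\varepsilon\}.
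\]
Expand $\Psi=\sum_kb_k(w)(v-1+\varepsilon)^k$.
Fix $\varepsilon'<\varepsilon$.
By Cauchy's estimate, there is a constant $C'$ independent of $k$ such that
\[
|b_k|\leq C'(\varepsilon')^{-k}\ \text{ on }\Delta,
\qquad
|b_k|\leq C'(2\varepsilon')^{-k}\ \text{ on }\{|w-w^0|\leq\varepsilon\}.
\]
Let $h$ be the harmonic measure of the small disc in $\Delta$, seen from $w=0$; set $h=1$ if the disc contains $0$.
Comparison with the Green function of $\Delta$ gives $h\geq c/\log(1/\varepsilon)$.
Since $\log|b_k|$ is subharmonic, we obtain $|b_k(0)|\leq C'(2^h\varepsilon')^{-k}$.
Let $\varepsilon'\uparrow\varepsilon$.

We conclude that the restriction of $\Psi$ to the diagonal $w=0$ continues analytically along the real axis up to $v=1+(2^h-1)\varepsilon$.
By Pringsheim's theorem, the series $S\mapsto P(S,S)$ converges up to the corresponding point.
On the diagonal, $\W(g)$ thus extends beyond $\mathcal E$ by a distance of at least $cmh\varepsilon$.
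The lemma now follows from~\eqref{eq:E}.
\end{proof}

\subsection{The proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{thm:imag}]
Write $g=G$, and observe that $g$ is summable because $m>0$.
By~\eqref{eq:trivial} we may suppose that $m$ is smaller than a universal constant.
The first inclusion in~\eqref{eq:round} follows from Lemma~\ref{lem:inner} and~\eqref{eq:E}.

Since $g$ takes comparable values at neighbouring points, its Wulff shape is determined by the even sublattice.
Hence $\W(g^\diamond)$ is the image of $\W(g)$ under $\lambda\mapsto(\lambda_1+\lambda_2,\lambda_1-\lambda_2)$.
This map multiplies lengths by $\sqrt2$ and sends the angle $\vartheta$ to $\pi/4-\vartheta$.
In particular, $m(g^\diamond)=\sqrt2\varrho(\pi/4)\leq2m$.
Applying Lemma~\ref{lem:inner} to both $g$ and $g^\diamond$ gives
\begin{equation}
\label{eq:twodirections}
\varrho(\pi/4)=(1+O(m^2))\,m.
\end{equation}

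Suppose that $\vartheta\in[\pi/8,3\pi/8]$ and that $\varrho(\vartheta)>(1+\delta)m$ for some $\delta\in(0,\delta_0]$.
Lemma~\ref{lem:harnack} and~\eqref{eq:twodirections} show that $\delta/\log(1/\delta)\leq Cm^2$.
For small $m$ this rules out $\delta=\delta_0$, and it forces $\delta\leq Cm^2\log(1/m)$.
This is the second inclusion for these angles.
The same argument applies to $g^\diamond$, for which the analogue of~\eqref{eq:twodirections} is equivalent to~\eqref{eq:twodirections}.
It covers the angles in $[-\pi/8,\pi/8]$.
The remaining angles follow by symmetry.
\end{proof}

\section{Steps and interfaces}
\label{sec:steps}

This section proves Theorems~\ref{thm:facet} and~\ref{thm:slab}.
It is essential that one and the same infinite-volume measure is reflection positive for all mirrors.
For the first two models, this rests on an FKG lattice condition for the distance to a plane of symmetry.

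\begin{lemma}
\label{lem:limit}
In each model of Definition~\ref{def:models}, $\mu_\Lambda$ converges locally along every increasing sequence $\Lambda\uparrow\Z^2$, to a Gibbs measure $\mu$ which does not depend on the sequence.
\end{lemma}

\begin{proof}
For the localised solid-on-solid model this is~\cite[Lemma~7.1]{LO}, which is deduced from the FKG lattice condition for the absolute height.
For the Ising slab it is the usual construction of the plus state.

For the horizontal interface we fold the system, following~\cite{Leb} and~\cite[Section~3]{JL}.
For $z\geq0$ put $s_{x,z}:=(\sigma_{x,z}+\sigma_{x,-1-z})/2$ and $t_{x,z}:=(\sigma_{x,z}-\sigma_{x,-1-z})/2$, and let $A:=\{t=0\}$.
Given $A$, the fields $s$ and $t$ are independent ferromagnetic Ising models on $A$ and on its complement, with free and plus boundary conditions respectively.
The law of $A$ satisfies the FKG lattice condition, because ferromagnetic partition functions with nonnegative fields are log-supermodular in the domain~\cite{Leb,JL}.

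If $\Lambda\subset\Lambda'$, then $\mu_\Lambda$ is $\mu_{\Lambda'}$ conditioned on $t=1$ over $\Lambda'\smallsetminus\Lambda$.
By the GKS inequalities, the conditional probability of this event given $A$ is decreasing in $A$.
The FKG inequality therefore shows that $A$ is stochastically increasing in $\Lambda$.
Couple the sets $A$ monotonically along the sequence.
By GKS again, the conditional correlations of $s$ increase and those of $t$ decrease, so that all of them converge.
This proves convergence.
The limit does not depend on the sequence, because any two increasing sequences have subsequences which can be interlaced.
\end{proof}

It follows that $\mu$ is invariant under all symmetries of $\Z^2$.
Moreover, let $\theta$ be the reflection in a mirror of $\Z^2$, and let $f$ be a bounded local function of the spins in one of the closed half-planes that it bounds.
Then
\begin{equation}
\label{eq:RP}
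\mu\big(f\cdot\overline{f\circ\theta}\big)\geq0.
\end{equation}
Indeed, it suffices to check this for $\mu_\Lambda$ with $\Lambda$ symmetric under $\theta$.
For mirrors through vertices it follows from the Markov property.
For mirrors through midpoints of edges it holds because $w$ is a positive definite kernel; see~\cite{FILS}.

\begin{lemma}
\label{lem:step}
The step function $G$ of each model is well defined, positive and admissible, and $G(x)/G(y)$ is bounded over pairs of neighbours.
\end{lemma}

\begin{proof}
Each factor of $f_\gamma$ is bounded away from zero and infinity.
If $\gamma$ and $\gamma'$ have the same endpoints, then $\alpha_\gamma-\alpha_{\gamma'}$ is the gradient of a finitely supported function $k:\Z^2\to\Z$.
The substitution $\phi_x\mapsto U^{k_x}\phi_x$ in the DLR equation then shows that $\mu(f_\gamma)=\mu(f_{\gamma'})$.
By translation invariance this number depends only on $b-a$.
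Extending a path by one step changes $f_\gamma$ by a bounded factor, which gives the bound on $G(x)/G(y)$.

Invariance of $\mu$ under quarter turns implies that of $G$.
For a reflection $\theta$, write $\gamma^*$ for the path $\theta\gamma$ traversed backwards.
Reflecting a path and reversing it each change the sign of its crossings, so that $f_{\gamma^*}=f_\gamma\circ\theta$.
Together with $G(-x)=G(x)$, this shows that $G$ is invariant under reflections.

It remains to prove reflection positivity.
Mirrors of the dual lattice are also mirrors of $\Z^2$.
Fix one, and let $H$ be a closed half-plane that it bounds.

Suppose first that the mirror contains a dual vertex $o$.
Then it contains no edge of $\Z^2$.
Join each dual vertex $a\in H$ to $o$ by a path $\gamma_a$ that crosses only edges with both endpoints in $H$.
The path $\gamma_a$ followed by $\gamma_b^*$ leads from $a$ to $\theta b$, and its two parts cross disjoint sets of edges.
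Therefore
\[
G(a-\theta b)=\mu\big(f_{\gamma_a}\cdot(f_{\gamma_b}\circ\theta)\big),
\]
and this kernel is positive semidefinite by~\eqref{eq:RP}.

Otherwise, the mirror is parallel to an axis and bisects a dual edge from some $o\in H$ to $\theta o$.
Choose the paths $\gamma_a$ from $a$ to $o$ within $H$, and insert this dual edge between $\gamma_a$ and $\gamma_b^*$.
The inserted edge contributes a positive factor which depends only on two spins on the mirror.
Absorb its square root into each $f_{\gamma_a}$, and apply~\eqref{eq:RP} as before.
\end{proof}

Theorem~\ref{thm:facet} is the combination of Lemma~\ref{lem:step} and Theorem~\ref{thm:imag}.

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
Let $R=kn$, and consider a box in $\Z^3$ with side $R$ in the directions $e_1$ and $e_3$, and with arbitrary length in the direction $e_2$.
Let $Z^+$ be its partition function with plus boundary conditions, and let $Z^\pm$ be the one with Dobrushin boundary conditions orthogonal to $e_2$.
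The surface tension $\tau$ is the limit of $-R^{-2}\log(Z^\pm/Z^+)$ for large boxes.

By flipping the spins in half of the box, $Z^\pm$ is obtained from $Z^+$ by changing the sign of the couplings across a cross-section.
Such a ratio of partition functions is non-increasing in the strength of each coupling, because changing signs of couplings cannot increase the modulus of a correlation.
Remove couplings in the direction $e_3$ so as to cut the box into $k$ slabs of thickness $n$ with free top and bottom.
Then let the lateral plus boundary of each slab recede to infinity.
Both operations weaken couplings, so that
\[
Z^\pm/Z^+\leq G(Re_1)^k.
\]
For every $m'<m$ we have $G(Re_1)\leq e^{-m'R}$ for large $R$.
Hence $m\leq n\tau$.

Finally, $\tau(\beta)\leq2\beta(\langle\sigma_0\rangle_\beta^+)^2$ by~\cite{BLP}, and the magnetisation tends to zero as $\beta\downarrow\beta_c$ by~\cite{ADS}.
The last statement now follows from Theorem~\ref{thm:facet}.
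\end{proof}

\section{The two-point function of the Ising model}
\label{sec:bulk}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
The plus state is the limit of the finite-volume plus measures along every exhausting sequence.
It therefore satisfies~\eqref{eq:RP} for every mirror of $\Z^d$.
Taking for $f$ a linear combination of centred spins shows that $G_\beta$ is admissible.
It decays exponentially for $\beta<\beta_c$ by~\cite{ABF}, and for $\beta>\beta_c$ by~\cite{DGR} if $d\geq3$ and by the exact solution if $d=2$.
The first statement thus follows from Theorem~\ref{thm:real}.

For the second statement, suppose first that $\beta<\beta_c$.
All constants below depend only on $d$ and $f$.
Put $A(r):=\hat G_\beta(r,0,\dots,0)$.
Lemma~\ref{lem:spectral}, applied to~\eqref{eq:reduce}, gives for $0<r\leq1\leq L$ that
\begin{equation}
\label{eq:regular}
c\min(1,(Lr)^{-2})\leq A(r)/A(1/L)\leq C\max(1,(Lr)^{-2}).
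\end{equation}
Write $\hat f$ for the Fourier transform of $f$ on $\R^d$, which decays faster than any power.
The function $\hat G_\beta$ is nonnegative and has average $1$ over $[-\pi,\pi]^d$.
Poisson summation therefore yields
\[
\Var_\beta\Phi_L(f\circ R)=\frac{L^{2d}}{(2\pi)^d}\int_{|p|\leq1}|\hat f(LRp)|^2\,\hat G_\beta(p)\,dp+O(1),
\]
uniformly in $R$.
Let $V$ be the value of the first term on the right when $\hat G_\beta(p)$ is replaced by $A(|p|)$.
It does not depend on $R$.
By the first statement and~\eqref{eq:regular}, the error made in this replacement is at most
\[
CL^{2d}\int_{|p|\leq1}|\hat f(Lp)|^2\,|p|^2A(|p|)\,dp\leq CL^{d-2}A(1/L),
\]
whereas $V\geq cL^dA(1/L)$ for large $L$.
Thus
\[
\Var_\beta\Phi_L(f\circ R)=(1+O(L^{-2}))\,V+O(1).
\]
Given the spins on the odd sublattice, the remaining spins are independent, with variances bounded below uniformly in $\beta\leq\beta_c$.
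Hence $\Var_\beta\Phi_L(f)\geq cL^d$ for large $L$, so that the term $O(1)$ is $O(L^{-2}V)$.
This proves the claim for $\beta<\beta_c$.

For fixed $L$, each variance is a finite linear combination of values of $G_\beta$.
These values converge as $\beta\uparrow\beta_c$ to the critical ones, since the Gibbs measure at $\beta_c$ is unique (see~\cite{ADS} and the references therein).
The bound therefore holds at $\beta_c$ as well.
\end{proof}

We end with a consequence of Theorem~\ref{thm:imag} for the correlation length.

\begin{corollary}
Let $d\geq2$ and $0<\beta<\beta_c(d)$.
Let $\W_\beta$ be the closure of the set of $\lambda\in\R^2\times\{0\}^{d-2}$ for which $\sum_xG_\beta(x)e^{\lambda\cdot x}$ converges, and let $m$ be its radius along an axis.
Then $\W_\beta/m$ converges to the unit disc as $\beta\uparrow\beta_c(d)$, at the rate given by~\eqref{eq:round}.
\end{corollary}

\begin{proof}
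Apply Theorem~\ref{thm:imag} to the function~\eqref{eq:reduce} with $p_3=\dots=p_d=0$.
Its values at neighbouring points are comparable by the GKS inequalities.
Its mass is positive by~\cite{ABF}, and it tends to zero at the critical point by Simon's inequality~\cite{Sim}.
\end{proof}

\end{document}
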